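\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
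\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The symplectic Deligne--Simpson problem]{The Deligne--Simpson problem for symplectic groups via symmetric representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when conjugacy classes of $\Sp_n(\bbC)$, none having $-1$ as an eigenvalue, contain matrices with product one and no common invariant subspace. The Jordan forms and eigenvalues are otherwise arbitrary. Such matrices exist exactly when the root-theoretic criterion for $\GL_n$ holds and the classes avoid one explicit family of rigid data. We realise the duality of representations by an involution of a rational surface, and use invariant curves to construct symplectic local systems. We then deform these to irreducible ones by analysing their split, ramified and one-sided composition factors. The exceptional family is detected by symmetric extensions.
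\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Given conjugacy classes $\cC_1,\dots,\cC_k$ in a complex matrix group $G$, the \emph{Deligne--Simpson problem} asks whether
\begin{equation}\label{eq:DS}
M_1M_2\cdots M_k=1,\qquad M_i\in\cC_i,
\end{equation}
has an \emph{irreducible} solution, meaning one with no proper non-zero invariant subspace. Equivalently, it asks which local monodromies occur for irreducible $G$-local systems on a punctured sphere.

For $G=\GL_n$, the first results are due to Simpson \cite{Si92}, Katz \cite{Katz} and Kostov \cite{Ko}. Crawley-Boevey \cite{CB03} solved the additive analogue in terms of a Kac--Moody root system. The corresponding condition for \eqref{eq:DS} was shown to be sufficient by Crawley-Boevey and Shaw \cite{CBS}. Proofs of its necessity were given recently by Crawley-Boevey and Hubery \cite{CBH}, Shu \cite{Sh} and Hennecart \cite{He}.

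The problem for other reductive groups is open; see the further directions in \cite{He}. For $\Sp_n$, the existence results for \eqref{eq:DS} that we know of in the literature concern special families. These include linearly rigid systems \cite{BH,Katz}, symplectically rigid systems of rank four \cite{BR}, and regular classes with generic eigenvalues \cite{KNP}. Dimension bounds for three punctures appear in \cite{Le}. The papers \cite{JY,KW} treat general groups in a different setting, with two singular points of which one is irregular.

Our starting point is the following dictionary for the additive problem in $\mathfrak{gl}_n$. It comes from the spectral correspondence \cite{BNR} and has been applied to Deligne--Simpson problems by Rains \cite{Ra}, Wen \cite{We}, and Lee and Lee \cite{LL}.

\begin{center}
\begin{tabular}{c|c|c}
\hline
 & \textbf{Rational surface} & \textbf{Matrices}\\ \hline\hline
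(A) & divisor class & Jordan forms\\ \hline
(B) & curve with an acyclic line bundle & tuple with sum zero\\ \hline
(C) & the curve is integral & the tuple is then irreducible\\ \hline
\end{tabular}
\end{center}

\subsection{Our goal}
We solve \eqref{eq:DS} for $G=\Sp_n$ whenever $-1$ is not an eigenvalue of any $\cC_i$. Let $m_{i,\xi,j}$ be the number of Jordan blocks of $M_i\in\cC_i$ with eigenvalue $\xi$ and size at least $j$.

\begin{definition}\label{def:exc}
The classes $\cC_1,\dots,\cC_k$ are \emph{exceptional} if the following hold.
\begin{enumerate}[(i)]
\item We have $\sum_i\dim\cC_i=2\dim\Sp_n$ and $\sum_i\rank(M_i-1)=2n$, and every Jordan block with eigenvalue $1$ has odd size.
\item Taking one $\xi$ from each pair $\{\xi,\xi^{-1}\}\neq\{1\}$, exactly four of the numbers $m_{i,\xi,j}$ are odd.
\item The four corresponding eigenvalues, after reordering and inverting some of them, satisfy $\xi_1\xi_2=\xi_3\xi_4=-1$.
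\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:intro}{\rm (Theorem \ref{thm:main})}
Let $\cC_1,\dots,\cC_k$ be conjugacy classes of $\Sp_n(\bbC)$ without the eigenvalue $-1$. Then \eqref{eq:DS} has an irreducible solution if and only if the classes are not exceptional and the $\GL_n$-classes containing them admit an irreducible solution.
\end{theorem}

The last condition is an explicit statement about roots, recalled in Theorem \ref{thm:GL}. Exceptional classes which satisfy it do exist (Example \ref{eg:exc}). Condition (iii) immediately gives the following.

\begin{corollary}
Suppose that the group generated by the eigenvalues does not contain $-1$, as happens for unipotent classes and for classes of odd order. Then \eqref{eq:DS} has an irreducible solution in $\Sp_n$ if and only if it has one in $\GL_n$.
\end{corollary}

This may be compared with the theorem of Belkale and Kumar \cite{BK}, which reduces the Hermitian eigenvalue problem in type $C$ to type $A$.

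The method has a parallel in work of Bazier-Matte, Chan and Wright \cite{BCW}. They study a non-orientable surface through its double cover, interpret the deck transformation as a contravariant duality, and match curves with symmetric representations in the sense of \cite{DW,BCI}. Our double cover is the surface in the dictionary, and its deck transformation reverses a holomorphic symplectic form. In their terminology, an irreducible representation $U$ contributes to a symplectic one in one of three ways.

\begin{center}
\begin{tabular}{ll}
(1) Split: & $U\oplus U^*$, where $U\not\cong U^*$.\\
(2) Ramified: & $U\oplus U^*$, where $U$ is orthogonal.\\
(3) One-sided: & $U$ itself, where $U$ is symplectic.
\end{tabular}
\end{center}

Two more constructions of \cite{BCW} have counterparts here. Their one-sided bands are cycles on which the involution acts by a half-turn, and such cycles replace integral curves in Proposition \ref{prop:curve}. Symmetric extensions account for the exceptional classes. We borrow their terminology, but use no theorem from \cite{BCW}.

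Invariant curves give symplectic Fuchsian systems. The main difficulty is that their monodromy may be reducible, because multiplicative relations among eigenvalues need not lift to logarithms. We show that only relations with at most four terms can prevent a deformation to an irreducible representation (Proposition \ref{prop:short}). These relations do lift, unless the classes are exceptional.

\subsection{Future direction}
We do not settle the case in which $-1$ is an eigenvalue, except when it can be removed by multiplying an even number of the classes by $-1$. Example \ref{eg:minus} shows that further obstructions occur there. Orthogonal groups are not treated.

\subsection{Structure of the paper}
Section \ref{sec:roots} reviews the root system and the results for $\GL_n$. Section \ref{sec:curves} proves the form of the dictionary that we need. In Section \ref{sec:inv} we add the involution and construct symplectic local systems. Section \ref{sec:factors} studies their composition factors under deformation. Section \ref{sec:main} contains the proof of the main theorem and two examples.

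\subsubsection{Conventions}
We work over $\bbC$, and $n\geq2$ is even. We assume $k\geq3$, since otherwise no solution is irreducible. We use the standard description of conjugacy classes in classical groups and Lie algebras, including their dimensions and closures \cite[Chapters 5 and 6]{CM}. In particular, conjugacy and the closure order in $\Sp_n$ and $\mathfrak{sp}_n$ are induced from $\GL_n$ and $\mathfrak{gl}_n$.

\section{Jordan types and roots}\label{sec:roots}
In this section we encode Jordan forms in a lattice and collect the standard facts used later.

\subsection{The lattice of types}
Fix a finite set $\Xi\subset\bbC^\times\setminus\{-1\}$ which is closed under inversion and contains $1$ and all eigenvalues of the $\cC_i$. A \emph{position} is a triple $(i,\xi,j)$ with $1\leq i\leq k$, $\xi\in\Xi$ and $1\leq j\leq n+1$. Let $\Lambda$ be the lattice of integer vectors $\beta=(r;m_{i,\xi,j})$ with $\sum_{\xi,j}m_{i,\xi,j}=r$ for every $i$. We call $r$ the \emph{rank}, and put
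\[
\beta\cdot\beta'=(k-2)rr'-\sum m_{i,\xi,j}m'_{i,\xi,j},\qquad
p(\beta)=1+\tfrac12\beta^2,\qquad q(\beta)=\prod\xi^{m_{i,\xi,j}}.
\]

A \emph{representation} is a tuple $(M_i)$ with product one. If it has dimension $r\leq n$ and eigenvalues in $\Xi$, the numbers $m_{i,\xi,j}$ of the introduction define its \emph{type} in $\Lambda$. The letter $\alpha$ always denotes the type of $(\cC_i)$, and $\cM$ is the variety of symplectic solutions of \eqref{eq:DS}.

Given an injective map $\lambda:\Xi\to\bbC$, we define the type of a tuple $(A_i)$ with eigenvalues in $\lambda(\Xi)$ in the same way. We put $\lambda(\beta)=\sum m_{i,\xi,j}\lambda(\xi)$.

Let $W$ be a representation without invariants or coinvariants. The cohomology classes which are trivial on each $\langle M_i\rangle$ form a space $H^1_{\rm par}(W)$, and
\begin{equation}\label{eq:scott}
\dim H^1_{\rm par}(W)=(k-2)\dim W-\sum_i\dim W^{M_i};
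\end{equation}
see \cite{Sc}. Here $\langle M_i\rangle$ means the local fundamental group at the $i$-th puncture. Taking $W=\Hom(U,U')$ gives \emph{Scott's inequality}: the types of non-isomorphic irreducible representations satisfy $\beta\cdot\beta'\geq0$.

For each $i$, order the pairs $(\xi,j)$ lexicographically, starting with $\xi=1$. With its form negated, $\Lambda$ is the root lattice of a star-shaped graph. The central simple root is the type $b_0$ of the trivial representation. Every other simple root has rank zero and entries $-1,+1$ in two consecutive positions. We write $e_{i,\xi,j}$ for the one with positions $(i,\xi,j)$ and $(i,\xi,j+1)$. If $\beta$ is the type of a tuple, then $\beta\cdot e_{i,\xi,j}\geq0$ counts Jordan blocks of size $j$.

For $\chi=q$ or $\lambda$, let $R_\chi$ be the set of positive roots in the kernel of $\chi$. Let $\Sigma_\chi$ consist of those $\beta\in R_\chi$ for which $p(\beta)>\sum_tp(\beta_t)$ whenever $\beta$ is a sum of two or more elements $\beta_t\in R_\chi$. Recall that $p\geq0$ on roots, with equality exactly on real roots.

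\begin{theorem}\label{thm:GL}
Let $\beta$ be the type of a tuple of conjugacy classes.
\begin{enumerate}[(a)]
\item {\rm \cite[Theorem 1]{CB03}} An irreducible tuple of type $\beta$ in $\mathfrak{gl}_r$ with sum zero exists if and only if $\beta\in\Sigma_\lambda$.
\item {\rm \cite{CBS}, \cite[Theorem 1.1]{CBH}, \cite{Sh}} An irreducible representation of type $\beta$ exists if and only if $\beta\in\Sigma_q$.
\end{enumerate}
Both statements remain valid if positions at which $\beta$ vanishes are deleted.
\end{theorem}

The next lemma follows \cite[Section 5]{CB01}.

\begin{lemma}\label{lem:conn}
Let $\alpha\in\Sigma_\chi$. If $\alpha=\beta+\beta'$, where $\beta$ and $\beta'$ are non-empty sums of elements of $R_\chi$, then $\beta\cdot\beta'\geq2$.
\end{lemma}
\begin{proof}
If two positive roots have positive product, their sum is a root. When one of them is real, this follows from root strings. When both are imaginary, a Weyl conjugate of the sum of least height lies in the fundamental region.

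By merging terms we can therefore write $\beta=\sum\beta_t$ with $\beta_t\in R_\chi$ and $\beta_s\cdot\beta_t\leq0$ for $s\neq t$. Then $p(\beta)\leq\sum p(\beta_t)$. The same applies to $\beta'$, so
\[
p(\beta)+p(\beta')<p(\alpha)=p(\beta)+p(\beta')+\beta\cdot\beta'-1.\qedhere
\]
\end{proof}

We also use the following consequence of \cite[Theorems 4.3 and 4.8]{Kac}.

\begin{lemma}\label{lem:graph}
Let a finite connected graph without loops have $e_{ac}$ edges between $a$ and $c$. Suppose that positive numbers $n_a$ satisfy $\sum_{c\neq a}e_{ac}n_c\leq2n_a$ for all $a$. Then the graph is a tree or a cycle, possibly of length two. For a cycle, the $n_a$ are equal and all the inequalities are equalities.
\end{lemma}

\subsection{Duality}
Dualising acts on types by the isometry $\sigma$ which exchanges $\xi$ and $\xi^{-1}$. We call $\lambda$ \emph{odd} if $\lambda(\xi^{-1})=-\lambda(\xi)$. A \emph{logarithm} is an odd map with $\exp(2\pi\sqrt{-1}\lambda(\xi))=\xi$. Logarithms exist because $-1\notin\Xi$.

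Choose one $\xi$ in each pair $\{\xi,\xi^{-1}\}\neq\{1\}$. Let $c(\beta)$ be the vector with entries $c_{i,\xi,j}=m_{i,\xi,j}-m_{i,\xi^{-1},j}$. For odd $\lambda$ we have
\begin{equation}\label{eq:c}
q(\beta)=\prod\xi^{c_{i,\xi,j}},\quad
\lambda(\beta)=\sum c_{i,\xi,j}\lambda(\xi),\quad
|c(\beta)|^2=\beta\cdot\sigma\beta-\beta^2.
\end{equation}

We call $b_0$ and the $e_{i,1,j}$ with $j$ even the \emph{branch roots}, and write $b$ for their sum. Put
\[
h(\beta)=b\cdot\beta=(k-2)r+\sum_{i,j}(-1)^jm_{i,1,j},\qquad
d(\beta)=\tfrac12\big(\beta^2+h(\beta)\big).
\]
The formula for $h$ shows that
\begin{equation}\label{eq:parity}
\beta\cdot\sigma\beta\equiv h(\beta)\pmod 2 .
\end{equation}
The dimension formulas for classical conjugacy classes give
\begin{equation}\label{eq:dim}
\sum_i\dim\cC_i-2\dim G=\tfrac12\big(\beta^2\pm h(\beta)\big)
\end{equation}
for classes of type $\beta$, with the plus sign for $G=\Sp_r$ and the minus sign for $G=\mathrm{O}_r$.

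In a symplectic matrix, unipotent blocks of each odd size come in pairs. Hence symplectic types satisfy
\begin{equation}\label{eq:even}
m_{i,1,1}+\dots+m_{i,1,j}\text{ is even for every even }j.
\end{equation}

If $\alpha\in\Sigma_q$, then $\alpha$ has non-negative product with every branch root; for $b_0$ this is Scott's inequality. In that case Definition \ref{def:exc}(i) says exactly that $\alpha^2=h(\alpha)=0$.

\subsection{Deformations}
The following device goes back to \cite{Si92,Ko}.

\begin{lemma}\label{lem:deform}
Let $(M_i)$ be a symplectic representation with only scalar endomorphisms. If $M_i'\in\Sp_n$ is sufficiently close to $M_i$, then there are conjugates of the $M'_i$, close to the $M_i$, with product one. The same holds for tuples with sum zero in $\mathfrak{sp}_n$, and in $\mathfrak{gl}_r$ if traces are preserved.
\end{lemma}
\begin{proof}
Consider $(g_i)\mapsto\prod g_iM_ig_i^{-1}$, or the analogous map to $[\mathfrak g,\mathfrak g]$. The cokernel of its differential at the identity is dual to the centraliser of the tuple in $[\mathfrak g,\mathfrak g]$, which is zero. Now apply the implicit function theorem.
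\end{proof}

\section{Spectral curves vs matrices}\label{sec:curves}
In this section we establish (A)--(C), allowing the curves to be reducible. We fix an injective map $\lambda:\Xi\to\bbC$.

\subsection{The surface}
Choose distinct points $a_1,\dots,a_k\in\bbC\subset\bbP^1$. Compactify the total space of $\omega_{\bbP^1}(\sum a_i)$ by a section $H_\infty$, and let $H$ be the zero section. Near $a_i$ we use the coordinates $t=z-a_i$ and $y$, where $y$ stands for the form $y\,dt/t$.

For each $i$ and $\xi$, blow up the point $(t,y)=(0,\lambda(\xi))$. Then blow up the intersection of the newest exceptional curve with the strict transform of the fibre, and continue until $n+1$ blow-ups have been made. Let $\pi:X\to\bbP^1$ be the resulting surface. Write $E_{i,\xi,j}$ and $\cE_{i,\xi,j}$ for the strict and total transforms of the exceptional curves, and $F_i$ for the strict transforms of the fibres.

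The order of vanishing $v_{i,\xi,j}$ along $E_{i,\xi,j}$ is the monomial valuation giving $y-\lambda(\xi)$ weight $1$ and $t$ weight $j$. The ideal $(t,(y-\lambda(\xi))^j)$ generates $\cO_X(-\cE_{i,\xi,1}-\dots-\cE_{i,\xi,j})$.

The canonical $2$-form $\Omega$, locally $dy\wedge dt/t$, has divisor $-D$, where $D=2H_\infty+\sum F_i$. It is therefore symplectic on $S=X\setminus D$. The map
\[
\beta\mapsto rH-\sum m_{i,\xi,j}\cE_{i,\xi,j}
\]
identifies $\Lambda$ isometrically with the classes orthogonal to all components of $D$.

By a \emph{curve} we mean a non-zero effective divisor on $X$ disjoint from $D$. An integral curve is \emph{vertical} if it is one of the $E_{i,\xi,j}$ with $j\leq n$, of class $e_{i,\xi,j}$. Otherwise it dominates $\bbP^1$ and is \emph{horizontal}. Let $\bbA(\beta)$ be the set of curves of class $\beta$.

\begin{lemma}\label{lem:system}
If $\bbA(\beta)$ is non-empty, it is an affine space of dimension at least $p(\beta)$. Equality holds if it has an integral member.
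\end{lemma}
\begin{proof}
Let $Z\in\bbA(\beta)$. Sections of $\cO_X(Z)$ are constant on the connected curve $D_{\rm red}$, so $\bbA(\beta)$ is the complement of a hyperplane in $|Z|$. The form $\Omega$ identifies $\cO_Z(Z)$ with $\omega_Z$. Since $H^1(\cO_X)=0$, we get
\[
\dim|Z|=h^0(\omega_Z)=p(\beta)-1+h^0(\cO_Z).\qedhere
\]
\end{proof}

For $r>0$, pushing forward to the ruled surface identifies $\bbA(\beta)$ with the set of polynomials $f=y^r+f_1y^{r-1}+\dots+f_r$ such that
\begin{equation}\label{eq:val}
v_{i,\xi,j}(f)\geq m_{i,\xi,1}+\dots+m_{i,\xi,j}\quad\text{at every position}.
\end{equation}
Here $f_l$ is a section of $\omega_{\bbP^1}(\sum a_i)^{\otimes l}$. Indeed, \eqref{eq:val} says that the corresponding divisor of class $\beta$ is effective, and the excess is the multiplicity of $E_{i,\xi,j}$ in it. This divisor contains no component of $D$ and has degree zero on each, so it misses $D$.

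\subsection{The correspondence}
A \emph{Higgs bundle} is a vector bundle $E$ on $\bbP^1$ with a map $\varphi:E\to E\otimes\omega_{\bbP^1}(\sum a_i)$. For $E=V\otimes\cO(-1)$, this amounts to a tuple of residues $A_i\in\End V$ with sum zero.

\begin{lemma}\label{lem:charpoly}
If the residues of $\varphi$ have type $\beta$, then $\det(y-\varphi)\in\bbA(\beta)$.
\end{lemma}
\begin{proof}
Near $y=\lambda(\xi)$, put $y-A_i$ in Smith normal form. Its non-unit entries are $(y-\lambda(\xi))^l$, where $l$ runs over the block sizes for $\lambda(\xi)$. The matrix $y-\varphi$ differs from $y-A_i$ by a multiple of $t$, so the corresponding rows have valuation at least $\min(l,j)$. Summing over the blocks gives \eqref{eq:val}.
\end{proof}

Call a line bundle $\cF$ on a reduced curve $Z$ \emph{good} if $H^0(\cF)=H^1(\cF)=0$ and every non-zero subsheaf supported on a proper subcurve has negative Euler characteristic. On an integral curve, a general line bundle of degree $p(Z)-1$ is good.

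\begin{lemma}\label{lem:push}
Let $\cF$ be a good line bundle on a reduced curve $Z$ of class $\beta$ and rank $1\leq r\leq n$. Then $\pi_*\cF\cong V\otimes\cO(-1)$ with $\dim V=r$. Multiplication by $y$ gives an irreducible tuple $(A_i)$ with sum zero, and
\[
\dim\ker(A_i-\lambda(\xi))^j\geq m_{i,\xi,1}+\dots+m_{i,\xi,j}.
\]
In particular, if $\beta$ is the type of a tuple of classes, the $A_i$ lie in their closures.
\end{lemma}
\begin{proof}
By the Leray spectral sequence, $R^1\pi_*\cF=0$ and $E=\pi_*\cF$ has no cohomology. This gives the form of $E$.

Let $\mu$ be the right-hand side of the inequality, and put $\cG=\cF(-\cE_{i,\xi,1}-\dots-\cE_{i,\xi,j})$. Locally over $\bbP^1$, this is a quotient of $\cF\oplus\cF$. The fibres have dimension at most one, so $R^1\pi_*\cG=0$ and $\chi(\pi_*\cG)=-\mu$. The map $\pi_*\cG\to E$ has torsion kernel, so its image has colength at least $\mu$. This image contains $(t,(y-\lambda(\xi))^j)E$, which proves the inequality.

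Suppose that $0\neq U\subsetneq V$ is invariant, and let $\cF'$ be the image of $U\otimes\pi^*\cO(-1)\to\cF$. Over the generic point of $\bbP^1$, the algebra $\pi_*\cO_Z$ is generated by $y$. Hence $\pi_*\cF'$ has rank $\dim U$ and equals $U\otimes\cO(-1)$. In particular, $\cF'$ is supported on a proper subcurve. Also $R^1\pi_*\cF'=0$, because $R^1\pi_*\cO_X=0$. Thus $\chi(\cF')=0$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:integral}
Every component of a curve of class $\alpha$ has class in $R_\lambda$. If $\alpha\in\Sigma_\lambda$, then $\bbA(\alpha)$ has an integral member.
\end{proposition}
\begin{proof}
The first claim is clear for vertical components. A horizontal component meets all $E_{i,\xi,j}$ non-negatively, so its class is the type of a tuple of conjugacy classes. Lemmas \ref{lem:push} and \ref{lem:deform} give an irreducible tuple of this type, and Theorem \ref{thm:GL}(a) applies.

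If $\alpha\in\Sigma_\lambda$, then $\bbA(\alpha)$ is non-empty by Theorem \ref{thm:GL}(a) and Lemma \ref{lem:charpoly}. By Lemma \ref{lem:system}, its non-integral members lie in countably many families, each of dimension at most $\sum p(\beta_t)<p(\alpha)$. These cannot cover $\bbA(\alpha)$.
\end{proof}

\section{Involution and symplectic local systems}\label{sec:inv}
In this section we construct points of $\cM$ from invariant curves. The passage from Prym data to symplectic forms is due to Hitchin \cite{Hi}. We assume that $\lambda$ is odd.

\subsection{Invariant curves}
The map $y\mapsto-y$ lifts to an involution $\iota$ of $X$. It acts on $\Lambda$ as $\sigma$ and satisfies $\iota^*\Omega=-\Omega$. Its fixed locus $B$ in $S$ is therefore a smooth curve, and the quotient $\rho:S\to Y$ is a double cover of a smooth surface. The function $t/y^j$ is a coordinate on $E_{i,1,j}$. So $B$ consists of the strict transform of $H$ and the $E_{i,1,j}$ with $j$ even. The classes of these curves are the branch roots.

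\begin{lemma}\label{lem:invdim}
If a curve $Z=\rho^*C$ has class $\beta$, then $\dim\bbA(\beta)^\iota\geq d(\beta)/2$. Equality holds if $Z$ is integral.
\end{lemma}
\begin{proof}
Taking invariants in the proof of Lemma \ref{lem:system} gives $\dim\bbA(\beta)^\iota=h^0(\cO_C(C))$. Since $\rho^*K_Y=-B$, we have
\[
\chi(\cO_C(C))=\tfrac12(C^2-K_Y\cdot C)=\tfrac14(\beta^2+b\cdot\beta).
\]
If $Z$ is integral, then $H^1(\omega_Z)=\bbC$ has trivial $\iota$-action. As $\Omega$ is anti-invariant, $H^1(\cO_Z(Z))$ has no invariants, and so $H^1(\cO_C(C))=0$.
\end{proof}

\begin{definition}
A \emph{one-sided cycle} is a reduced curve $\Gamma_1+\dots+\Gamma_{2l}$, disjoint from $B$, whose components meet transversally in a cycle on which $\iota$ acts by the half-turn $\Gamma_a\mapsto\Gamma_{a+l}$.
\end{definition}

\begin{proposition}\label{prop:curve}
If $\alpha\in\Sigma_\lambda$, then $\bbA(\alpha)^\iota$ contains an integral curve or a one-sided cycle.
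\end{proposition}
\begin{proof}
Let $f$ define an integral member of $\bbA(\alpha)$. Its even part $f^+=(f(y)+f(-y))/2$ defines an invariant member. The polynomials $f$ and $f^+$ agree on $y=0$. For even $j$, the initial form of $f$ for $v_{i,1,j}$ has even weight by \eqref{eq:even}, so it involves only even powers of $y$. Thus the curve of $f^+$ contains no component of $B$. It is therefore a pull-back from $Y$, and $\dim\bbA(\alpha)^\iota\geq d(\alpha)/2$.

The invariant curves without components in $B$ form a dense open subset of $\bbA(\alpha)^\iota$. Sort them by the classes and multiplicities of their components and by the action of $\iota$ on these. One of the resulting countably many families has dimension at least $d(\alpha)/2$. Let $Z=\Gamma_1+\dots+\Gamma_s$ belong to it, with components repeated according to multiplicity. If $s=1$ we are done, so assume $s\geq2$.

An invariant component $\Gamma$ moves in dimension $d(\Gamma)/2$, and a pair $\Gamma+\iota\Gamma$ moves in dimension at most $p(\Gamma)$. Hence
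\begin{equation}\label{eq:count}
d(\alpha)\leq\sum_{\iota\Gamma_a=\Gamma_a}d(\Gamma_a)+\sum_{\iota\Gamma_a\neq\Gamma_a}p(\Gamma_a).
\end{equation}
Using $d=p-1+h/2$, we rewrite this as
\[
\Big(p(\alpha)-1-\sum_ap(\Gamma_a)\Big)+\#\{a:\iota\Gamma_a=\Gamma_a\}+\frac12\sum_{\iota\Gamma_a\neq\Gamma_a}B\cdot\Gamma_a\leq0.
\]
All three terms are non-negative, so all vanish. Thus no component is invariant, and $Z$ misses $B$. Equality in \eqref{eq:count} also forces every repeated component to have $p=0$, since its parameters were counted more than once.

The vanishing of the first term says that $\sum_a\Gamma_a\cdot(Z-\Gamma_a)=2s$. By Lemma \ref{lem:conn}, each summand is $2$. So the multiplicities $n_\Gamma$ of the distinct components satisfy
\[
\sum_{\Gamma'\neq\Gamma}(\Gamma\cdot\Gamma')\,n_{\Gamma'}=2-(n_\Gamma-1)\Gamma^2=2n_\Gamma.
\]
The intersection graph is connected by Lemma \ref{lem:conn}, so Lemma \ref{lem:graph} applies.

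An involution of a tree without fixed vertices reverses an edge. That edge would be a fixed point of $\iota$ on $Z$, so the graph is a cycle. If the common multiplicity exceeded one, all components would have square $-2$. Then $Z_{\rm red}^2=0$, contrary to Lemma \ref{lem:conn}. Hence $Z$ is reduced, and $s$ is even.

For $s\geq4$, consecutive components have intersection number one. For $s=2$, they meet in two distinct points, because $\iota$ acts freely. In both cases they meet transversally. The action on the vertices and edges of the cycle is free, so it is the half-turn.
\end{proof}

\subsection{Self-dual line bundles}
Let $Z=\rho^*C$ be a curve given by Proposition \ref{prop:curve}. The norm of a line bundle on $Z$ satisfies $\rho^*\Nm\cF\cong\cF\otimes\iota^*\cF$, equivariantly for the exchange of the factors.

\begin{lemma}\label{lem:prym}
There is a good line bundle $\cF$ on $Z$ with $\Nm\cF\cong\cO_C(C)$.
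\end{lemma}
\begin{proof}
Start with a line bundle of degree $\frac12Z\cdot\Gamma$ on each component $\Gamma$. This degree is $p(Z)-1$ in the integral case and $p(\Gamma)$ for a cycle. The norm has the same multidegree as $\cO_C(C)$. The group $\Pic^0(C)$ is divisible and $\Nm\rho^*$ is squaring, so we can arrange $\Nm\cF\cong\cO_C(C)$. Then $\chi(\cF)=0$ and $\cF\otimes\iota^*\cF\cong\omega_Z$.

If $Z=Z'+Z''$ is a proper decomposition, a subsheaf with support $Z'$ has Euler characteristic at most
\[
\chi(\cF|_{Z'}(-Z''))=-\tfrac12Z'\cdot Z''<0.
\]
It remains to arrange $H^0(\cF)=0$.

For integral $Z$ we use Mumford's argument \cite{Mu}. Suppose that $h^0(\cF)=g>0$, and let $x$ be a general smooth point. By duality, $h^1(\cF(\iota x))=h^0(\cF(-x))=g-1$, so $H^0(\cF(\iota x))=H^0(\cF)$. Hence $\cF(\iota x-x)$ has $g-1$ independent sections and the same norm. We repeat until there are none.

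Now let $Z$ be a cycle, and let $x_a$ be the node joining $\Gamma_a$ to $\Gamma_{a+1}$. Twisting by $\cG\otimes\iota^*\cG^{-1}$, with $\cG$ of multidegree zero, preserves the norm. It allows us to prescribe the restrictions to $\Gamma_1,\dots,\Gamma_l$, and these determine the others. For a general choice, $H^0(\cF|_{\Gamma_a}(-x))=0$ for all $a$ and for $x=x_{a-1},x_a$. Consequently a section vanishing at one of these nodes is zero.

For $v\in H^0(\cF)$, the section $v\,\iota^*v$ of $\cO_Z(Z)$ is invariant. It therefore gives an anti-invariant section of $\omega_Z$. Let $\kappa_a$ be its residue at $x_a$ along $\Gamma_a$. The residue theorem gives $\kappa_{a+1}=\kappa_a$, and anti-invariance gives $\kappa_{a+l}=-\kappa_a$. Thus $\kappa_a=0$. So $v$ vanishes at $x_a$ or at $x_{a+l}$, and $v=0$.
\end{proof}

\begin{proposition}\label{prop:schur}
Let $\alpha\in\Sigma_q$, and let $\lambda$ be a logarithm. Then $\cM$ has a non-empty open subset of representations $V$ such that $\End V=\bbC$ and the type $\beta$ of every proper non-zero subrepresentation has $\lambda(\beta)\neq0$.
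\end{proposition}
\begin{proof}
We have $\lambda(\alpha)=0$ and $R_\lambda\subset R_q$, so $\alpha\in\Sigma_\lambda$. Take $Z$ and $\cF$ as above. Using the trace $\Tr:\pi_*\omega_Z\to\omega_{\bbP^1}$, define a pairing on $\pi_*\cF\cong\cO(-1)^n$ by
\[
\langle v,v'\rangle=\Tr(v\,\iota^*v').
\]
It is generically non-degenerate. It is also constant, since $\omega_{\bbP^1}=\cO(-2)$. The anti-invariance of $\Omega$ makes the pairing skew-symmetric, and that of $y$ makes multiplication by $y$ skew-adjoint. Lemmas \ref{lem:push} and \ref{lem:deform} now give an irreducible tuple $(A_i)$ of type $\alpha$ in $\mathfrak{sp}_n$ with sum zero.

Let $V$ be the monodromy of $d-\sum A_i\,dz/(z-a_i)$. No two values of $\lambda$ differ by a non-zero integer. So $V\in\cM$, and the trivial bundle is the Deligne extension of $V$ with exponents $\lambda$. Endomorphisms of $V$ extend to constant matrices commuting with the $A_i$, and hence are scalar.

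A subrepresentation of type $\beta$ extends to an invariant subbundle of degree $\pm\lambda(\beta)$. A subbundle of degree zero of a trivial bundle is constant, so irreducibility of $(A_i)$ gives the second property.

Both properties are open. For the second, $\lambda(\beta)$ depends only on the local characteristic polynomials, and having an invariant subspace with given such polynomials is a closed condition.
\end{proof}

\section{Symmetric representations vs composition factors}\label{sec:factors}
In this section we find out which composition factors can persist when a point of $\cM$ is deformed. For an irreducible representation $U$ of type $\beta$, put
\[
s(U)=\begin{cases}
p(\beta)&\text{if $U$ is split},\\
p(\beta)-1-h(\beta)/2&\text{if $U$ is ramified},\\
p(\beta)-1+h(\beta)/2&\text{if $U$ is one-sided}.
\end{cases}
\]
Irreducible representations of type $\beta$ have $2p(\beta)$ moduli. Thus a split pair has $s(U)+s(U^*)$ moduli. By \eqref{eq:dim}, a self-dual $U$ has $s(U)$ moduli as a representation of its own kind. In all cases $0\leq s(U)\leq2p(\beta)$.

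\subsection{The symplectic form}
We recall the form constructed in \cite{GHJW,AMM}. A conjugacy class $\cC$ carries the $2$-form
\[
\omega_\cC([a,M],[a',M])=\tfrac12\tr(a'MaM^{-1}-aMa'M^{-1}).
\]
With $P_i=M_1\cdots M_i$, put
\[
\omega=\sum_iM_i^*\omega_{\cC_i}+\frac12\sum_{i\geq2}\tr(P_{i-1}^{-1}dP_{i-1}\wedge dM_i\,M_i^{-1}).
\]
On a family of solutions of \eqref{eq:DS}, this form is unchanged by parameter-dependent conjugation. For $G=\GL_r$ or $\Sp_n$, the solutions with scalar endomorphisms form a manifold, and the kernel of $\omega$ is the tangent space to the $G$-orbit. In particular, $\omega$ has rank $d(\alpha)$ at such points of $\cM$.

The next lemma is a version of the familiar fact that a conjugacy class meets a Borel subgroup in an isotropic subvariety.

\begin{lemma}\label{lem:triangular}
Consider a holomorphic family of block triangular representations. Suppose that its type and the types of its diagonal blocks are constant. Then its form $\omega$ is the sum of the forms of the blocks.
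\end{lemma}
\begin{proof}
The second sum in $\omega$ clearly depends only on the diagonal blocks. For the first, let $P$ be the block triangular group and let $M(u)\in\cC\cap P$ be a connected family. Let its diagonal part $\bar M(u)$ lie in a class $\bar\cC$ of the Levi factor. We show that $\Delta=M^*\omega_\cC-\bar M^*\omega_{\bar\cC}$ vanishes. It suffices to do so on a non-empty open set.

If $a$ and a tangent vector $T$ are block triangular, then
\[
\omega_\cC([a,M],T)=\tfrac12\tr\big(a(M^{-1}T+TM^{-1})\big)
\]
depends only on their diagonal blocks. Hence conjugation by a $P$-valued function does not change $\Delta$.

Write $M(u)=g(u)M_0g(u)^{-1}$ locally, and choose a Borel subgroup $Q$ containing $M_0$. There are finitely many $(P,Q)$-double cosets, so after shrinking we may assume that $g(u)$ stays in one of them. We replace $(M_0,Q)$ by a conjugate and remove the factor in $P$. This reduces us to the case $g(u)\in Q$, in which $M^*\omega_\cC=0$ by its defining formula.

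If $P$ is a Borel subgroup, then $\bar\cC$ is a point and $\Delta=0$. So every triangular family in a conjugacy class is isotropic. For general $P$, the family $\bar M(u)$ lies in the image of $P\cap Q$, which is a Borel subgroup of the Levi factor. Hence $\bar M^*\omega_{\bar\cC}=0$ as well.
\end{proof}

\begin{corollary}\label{cor:rank}
Let $V\in\cM$ have $\End V=\bbC$. Every neighbourhood of $V$ contains a representation whose distinct composition factors $U_a$ satisfy
\begin{equation}\label{eq:rank}
d(\alpha)\leq\sum_as(U_a).
\end{equation}
\end{corollary}
\begin{proof}
Consider points of $\cM$ together with a composition series. Sort these pairs by the types and kinds of the factors and by the isomorphisms and dualities among them. This gives finitely many constructible sets. By Sard's theorem, one of them has a holomorphic section over a non-empty open subset of the given neighbourhood.

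After conjugation we may assume that the flag is constant there. By Lemma \ref{lem:triangular}, the form $\omega$ is pulled back along the map recording the isomorphism classes of the factors. This map has rank at most $\sum s(U_a)$, while $\omega$ has rank $d(\alpha)$.
\end{proof}

\subsection{Persistent factors}

\begin{proposition}\label{prop:short}
Let $\alpha\in\Sigma_q$, and let $V\in\cM$ be reducible and satisfy \eqref{eq:rank}. Then the type $\beta$ of each composition factor satisfies one of the following.
\begin{enumerate}[(a)]
\item $|c(\beta)|^2\leq2$.
\item $\alpha=\beta+\sigma\beta$ and $\alpha^2=h(\alpha)=0$. Moreover, $c(\beta)$ has exactly four non-zero entries, each equal to $\pm1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Passing to the semisimplification can only increase $\dim\ker(M_i-\xi)^j$. Hence
\[
\alpha=\sum_{a\in I}n_a\beta_a,\qquad n_a>0,
\]
where $I$ indexes the distinct composition factors together with some of the roots $e_{i,\xi,j}$. The coefficient of $e_{i,\xi,j}$ is the increase just mentioned. Every $\beta_a$ lies in $R_q$, and duality acts on $I$ preserving the $n_a$.

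Distinct indices have $\beta_a\cdot\beta_{a'}\geq0$. For two composition factors this is Scott's inequality, and otherwise it is immediate. Likewise a branch root has non-negative product with each $\beta_a$ other than itself.

The semisimplification is symplectic. Indeed, an irreducible subrepresentation $U$ is either non-degenerate or isotropic, and we can pass to $U^\perp$ or $U^\perp/U$. So the trivial representation occurs an even number of times. Together with \eqref{eq:even}, this shows that $n_a$ is even whenever $\beta_a$ is a branch root.

Write $p_a=p(\beta_a)$ and $x_a=\alpha\cdot\beta_a$. Put $s_a=s(U_a)$ for composition factors and $s_a=0$ otherwise. Lemma \ref{lem:conn} gives $x_a\geq2p_a$, and \eqref{eq:rank} becomes
\begin{equation}\label{eq:sum}
\sum_{a\in I}(n_ax_a-2s_a)+b\cdot\alpha\leq0.
\end{equation}
Write $b=b'+b''$, where $b'$ is the sum of the branch roots occurring in $I$.

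\smallskip
\textbf{Claim 1}: We have $h(\alpha)=0$ and $n_ax_a=2s_a$ for all $a$. No one-sided factor has multiplicity one.

\textit{Proof of Claim}: Let $J$ be the set of one-sided factors of multiplicity one. The other one-sided factors have $2s_a\leq4p_a\leq n_ax_a$. All remaining indices have $s_a\leq p_a$; for ramified factors, note that $h\geq0$ except for the trivial representation, where $h=-2$. So the terms of \eqref{eq:sum} outside $J$ are non-negative.

For $a\in J$, put $N_a=\beta_a\cdot(\alpha-\beta_a)$. Then $x_a-2s_a=N_a-b\cdot\beta_a$. We have $N_a\geq2$, and $N_a\geq2b'\cdot\beta_a$ because branch roots have even multiplicity. Hence $N_a>b'\cdot\beta_a$. Furthermore,
\[
b\cdot\alpha\geq b''\cdot\alpha\geq\sum_{a\in J}b''\cdot\beta_a.
\]
If $J$ were non-empty, the left side of \eqref{eq:sum} would therefore be positive. So $J$ is empty, and every term vanishes. $\blacksquare$

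\smallskip
\textbf{Claim 2}: The graph on $I$ with edge multiplicities $\beta_a\cdot\beta_{a'}$ is a tree or a cycle. If it is a cycle, then all $n_a=1$.

\textit{Proof of Claim}: Put
\[
T_a=\sum_{a'\neq a}n_{a'}\,\beta_a\cdot\beta_{a'}=x_a-n_a(2p_a-2).
\]
Claim 1 leaves three possibilities.
\begin{itemize}
\item If $p_a=0$, then $x_a=0$ and $T_a=2n_a$.
\item If $p_a>0$ and $U_a$ is not one-sided, then $n_a=1$, $x_a=2p_a$ and $T_a=2n_a$.
\item If $p_a>0$ and $U_a$ is one-sided, then $n_a=2$, $x_a=2p_a$ and $T_a<2n_a$.
\end{itemize}
The graph is connected by Lemma \ref{lem:conn}, so Lemma \ref{lem:graph} applies. For a cycle with common multiplicity greater than one, only the first possibility can occur. Then $(\sum\beta_a)^2=0$, contrary to Lemma \ref{lem:conn}. $\blacksquare$

\smallskip
A self-dual factor has $c(\beta)=0$. For a split factor, let $e=\beta\cdot\sigma\beta$. Claim 2 gives $e\leq2$, and \eqref{eq:c} gives $|c(\beta)|^2=e+2-2p(\beta)$. So (a) holds unless $p(\beta)=0$ and $e\in\{1,2\}$.

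Suppose that $e=1$. By \eqref{eq:parity}, $b\cdot\beta$ is odd. Since $b''\cdot\alpha=0$, we have $b''\cdot\beta=0$. So some branch root occurs in $I$. Its multiplicity is even, which rules out a cycle. Duality fixes this vertex and reverses an edge, which rules out a tree.

Thus $e=2$, the graph is a cycle of length two, and $\alpha=\beta+\sigma\beta$ has square zero. Finally $|c(\beta)|^2=4$. A single entry $\pm2$ would give $\xi^2=1$ for some $\xi\neq1$ in $\Xi$, which is impossible. So (b) holds.
\end{proof}

\section{Irreducible symplectic solutions}\label{sec:main}
In this section we prove the two implications of the main theorem.

\subsection{Non-exceptional classes}

\begin{lemma}\label{lem:log}
Let $\xi_1,\dots,\xi_4\in\Xi\setminus\{1\}$ fail Definition \ref{def:exc}(iii). Then there is a logarithm $\lambda$ such that, for all signs $\epsilon_t$, the relation $\prod\xi_t^{\epsilon_t}=1$ implies $\sum\epsilon_t\lambda(\xi_t)=0$.
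\end{lemma}
\begin{proof}
If no relation holds, any logarithm works. Otherwise we may assume that $\xi_1\xi_2\xi_3\xi_4=1$. By hypothesis, no two of the $\xi_t$ have product $-1$.

Suppose that two have product $1$, say $\xi_1\xi_2=\xi_3\xi_4=1$. Every relation then reads $\xi_1^u\xi_3^v=1$ with $u,v\in\{0,\pm2\}$. As $\xi_t\neq\pm1$, either $u=v=0$, or $\xi_1\xi_3^{\epsilon}=\pm1$ with $\epsilon=v/u$. The value $-1$ would give condition (iii). So every logarithm works.

Suppose that no two have product $1$. Any relation other than the given one and its inverse would imply $\xi_t^2=1$ or $(\xi_s\xi_t)^2=1$, so there is none. Some value occurs exactly once among the $\xi_t$, since otherwise $(\xi_s\xi_t)^2=1$ for some $s\neq t$. Its inverse does not occur. Changing the logarithm of this value by an integer, we obtain $\sum\lambda(\xi_t)=0$.
\end{proof}

\begin{proposition}\label{prop:exist}
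If $\alpha\in\Sigma_q$ and the classes are not exceptional, then $\cM$ contains an irreducible representation.
\end{proposition}
\begin{proof}
If conditions (i) and (ii) of Definition \ref{def:exc} hold, choose $\lambda$ by Lemma \ref{lem:log}. Otherwise choose any logarithm. By Corollary \ref{cor:rank}, the open set of Proposition \ref{prop:schur} contains some $V$ satisfying \eqref{eq:rank}.

Suppose that $V$ has a proper irreducible subrepresentation, of type $\beta$. Then $q(\beta)=1$ and $\lambda(\beta)\neq0$. We apply Proposition \ref{prop:short} and \eqref{eq:c}.

In case (a), the relation $q(\beta)=1$ is empty or has the form $\xi\xi'=1$. So $\lambda(\beta)=0$ because $\lambda$ is odd. In case (b), the non-zero entries of $c(\beta)$ mark exactly the odd entries of $\alpha=\beta+\sigma\beta$. So (i) and (ii) hold, and $\lambda(\beta)=0$ by the choice of $\lambda$. Both cases are contradictory.
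\end{proof}

\subsection{Exceptional classes and symmetric extensions}
We first bound the number of solutions for generic eigenvalues. For semisimple classes, let $\tau_1,\dots,\tau_N$ list one eigenvalue from each pair $\{\xi,\xi^{-1}\}\neq\{1\}$ of each class.

\begin{lemma}\label{lem:two}
Suppose that the classes are semisimple, that $\alpha^2=h(\alpha)=0$, and that $\tau_1,\dots,\tau_N$ are algebraically independent over $\mathbb Q$. Then $\cM$ contains at most two irreducible representations up to isomorphism.
\end{lemma}
\begin{proof}
We may assume that there is one, so that $\alpha\in\Sigma_q$. After applying an automorphism of $\bbC$, we may also assume that the $\tau_t$ are positive real numbers.

We use Simpson's correspondence \cite{Si90} in the following special case. Irreducible local systems with semisimple local monodromy and positive eigenvalues $\xi$ correspond bijectively to stable Higgs bundles of degree zero with trivial filtration and semisimple residues. The residues have eigenvalues $\lambda(\xi)=\kappa\log\xi$ with the same multiplicities, for a fixed constant $\kappa\neq0$. The correspondence respects duals and tensor products. So it suffices to count symplectic Higgs bundles $(E,\varphi)$ with residues of type $\alpha$.

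We have $\alpha\in\Sigma_\lambda$; let $Z$ be given by Proposition \ref{prop:curve}. The horizontal part of $Z$ has non-negative entries $m_{i,\xi,j}$, with the same sums over $j$ as $\alpha$. Its entries with $j=1$ are at least those of $\alpha$. As $\alpha$ is supported at $j=1$, the horizontal part has class $\alpha$, and each component involves only positions occurring in $\alpha$. By \eqref{eq:c} and the independence of the $\tau_t$, the class of each component is $\sigma$-invariant.

A one-sided cycle with $p(Z)=1$ has components of square $-2$, so this would give $\Gamma\cdot\iota\Gamma=-2$. Hence $Z$ is integral. It has arithmetic genus one and misses $B$. A singular point would be unique and thus fixed by $\iota$, so $Z$ is smooth. By Lemma \ref{lem:invdim}, it is the only member of $\bbA(\alpha)^\iota$.

The characteristic polynomial of $\varphi$ is even, so it defines $Z$. Near $a_i$, split $E$ according to the eigenvalues of the residue. By semisimplicity, $(\varphi-\lambda(\xi))/t$ preserves the corresponding summand. The functions $t$ and $(y-\lambda(\xi))/t$ are coordinates along $E_{i,\xi,1}\setminus E_{i,\xi,2}$, and $Z$ misses $E_{i,\xi,2}$. Therefore $E(-1)=\pi_*\cF$ for a line bundle $\cF$ on $Z$.

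By duality for the finite map $Z\to\bbP^1$, the symplectic form is the trace of an isomorphism $\cF\otimes\iota^*\cF\to\omega_Z$. Skew-symmetry says that the induced isomorphism with $\cO_Z(Z)$ is equivariant. Thus $\Nm\cF\cong\cO_C(C)$, where $C=Z/\iota$. The norm for an \'etale double cover of elliptic curves has kernel of order two, so there are at most two such $\cF$.
\end{proof}

\begin{proposition}\label{prop:nonexist}
If the classes are exceptional, then $\cM$ contains no irreducible representation.
\end{proposition}
\begin{proof}
Suppose that $V_0\in\cM$ is irreducible. We will produce three solutions for generic eigenvalues.

\smallskip
\textbf{Claim 1}: We may assume that the classes are semisimple, that the $\tau_t$ of odd multiplicity are $\tau_1,\dots,\tau_4$, that $\tau_1\tau_2=\tau_3\tau_4=-1$, and that $\tau_1,\tau_3,\tau_5,\tau_6,\dots,\tau_N$ are algebraically independent.

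\textit{Proof of Claim}: The unipotent blocks have odd size, so they come in pairs. Hence $M_i$ is conjugate to $\mathrm{diag}(g,g^{-\top})$, where $g$ is in Jordan form and has only one eigenvalue from each pair.

In every block of $g$ with eigenvalue $\xi\neq1$, replace the $j$-th diagonal entry by a nearby number depending only on $(i,\xi,j)$. In every unipotent block of size $2l+1$, replace the diagonal by $1,\eta_{i,1}^{\pm1},\dots,\eta_{i,l}^{\pm1}$, with the $\eta_{i,j}$ near $1$. Choose all these numbers generically, subject to the two relations.

The new classes are semisimple, and their multiplicities are the old numbers $m_{i,\xi,j}$. The eigenvalue $1$ has multiplicity $m_{i,1,1}$, and each $\eta_{i,j}$ has even multiplicity. So the new classes are exceptional, and Lemma \ref{lem:deform} gives an irreducible solution for them. $\blacksquare$

\smallskip
Now $\alpha\in\Sigma_q$ and $\alpha^2=h(\alpha)=0$. Delete the positions at which $\alpha$ vanishes. Then all elements of $R_q$ have positive rank. Let $\gamma_t$ be the root of rank zero with entry $+1$ at $\tau_t$ and $-1$ at $\tau_t^{-1}$. The $\gamma_t$ are orthogonal to each other and to $\alpha$. The product of their reflections is $\sigma$, so $\sigma$ preserves $R_q$. Put
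\[
\beta_\pm=\tfrac12\big(\alpha+\gamma_1+\gamma_2\pm(\gamma_3+\gamma_4)\big)\in\Lambda.
\]
These are types of semisimple classes of rank $n/2$. They satisfy $q(\beta_\pm)=1$, $\beta_\pm^2=-2$ and $\beta_\pm+\sigma\beta_\pm=\alpha$.

\smallskip
\textbf{Claim 2}: Both $\beta_+$ and $\beta_-$ lie in $\Sigma_q$.

\textit{Proof of Claim}: By \cite[Proposition 5.7]{Kac}, some Weyl group element $w$ takes $\alpha$ to $l\delta$, where $\delta$ is the minimal imaginary root of an extended Dynkin subgraph. The root $\alpha/l$ is $\sigma$-invariant, so it lies in $R_q$. Since $\alpha\in\Sigma_q$, we get $l=1$. Thus $\alpha$ is indivisible.

Each $w\gamma_t$ is orthogonal to $\delta$. It is therefore supported either on that subgraph or on a type $A$ subgraph not adjacent to it. A non-empty sum of mutually orthogonal roots of type $A$ is never divisible by two. Since $\delta+\sum_{t\leq4}w\gamma_t\in2\Lambda$, all four roots lie in the affine lattice. So does $w\beta_\pm$, which has square $-2$ and is therefore a root \cite[Proposition 5.10]{Kac}. Hence $\beta_\pm\in R_q$.

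Suppose that $\beta_\pm=\theta_1+\dots+\theta_s$ in $R_q$ with $s\geq2$. Lemma \ref{lem:conn} gives $\alpha\cdot\theta_a\geq2p(\theta_a)$. These products sum to zero, so $\alpha\cdot\theta_a=0$ and $\theta_a^2=-2$ for all $a$.

Some term $\theta$ has $c(\theta)\neq0$. The relation $q(\theta)=1$ forces $c(\theta)=(u,u,v,v,0,\dots,0)$ with $u\equiv v\pmod2$. So $|c(\theta)|^2\geq4$, and \eqref{eq:c} gives $(\theta+\sigma\theta)^2\geq0$. By the Hodge index theorem, a vector of non-negative square orthogonal to $\alpha$ is proportional to $\alpha$. But $\theta+\sigma\theta$ has rank strictly between $0$ and $n$, contradicting indivisibility. $\blacksquare$

\smallskip
By Theorem \ref{thm:GL}(b), there are irreducible representations $L_\pm$ of types $\beta_\pm$. They are not self-dual. Formula \eqref{eq:scott} gives
\[
\dim H^1_{\rm par}(\mathrm{Sym}^2L_\pm)=\tfrac12\big(\beta_\pm\cdot\sigma\beta_\pm+h(\beta_\pm)\big)=1.
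\]
The space $\mathrm{Sym}^2L_\pm$ is the unipotent radical of the stabiliser of $L_\pm$ in $\Sp(L_\pm\oplus L_\pm^*)$. A non-zero class therefore defines a non-split symmetric extension
\[
0\to L_\pm\to V_\pm\to L_\pm^*\to0.
\]
It is symplectic and splits at every puncture, so $V_\pm\in\cM$. Its two factors are non-isomorphic, so $\End V_\pm=\bbC$.

The representations $V_0,V_+,V_-$ have pairwise different characters. By Lemma \ref{lem:deform}, all three deform to solutions for a common nearby choice of algebraically independent $\tau_1,\dots,\tau_N$. These still have different characters and only scalar endomorphisms.

Suppose that one of them, say $V$, is reducible. By \eqref{eq:c}, the types of its composition factors are $\sigma$-invariant roots. They therefore lie in $R_q$ for the undeformed $q$. They sum to $\alpha$, so they all have $p=0$. An irreducible subrepresentation $U$ of type $\beta$ then has $\beta\cdot\sigma\beta=-2$, and Scott's inequality gives $U\cong U^*$. The composite $V\cong V^*\to U^*\cong U\to V$ is not scalar, a contradiction.

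So all three deformations are irreducible. This contradicts Lemma \ref{lem:two}.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{thm:main}
Let $\cC_1,\dots,\cC_k$ be conjugacy classes of $\Sp_n(\bbC)$ without the eigenvalue $-1$, and let $\alpha$ be their type. Then \eqref{eq:DS} has an irreducible solution if and only if $\alpha\in\Sigma_q$ and the classes are not exceptional.
\end{theorem}
\begin{proof}
Necessity follows from Theorem \ref{thm:GL}(b) and Proposition \ref{prop:nonexist}. Sufficiency is Proposition \ref{prop:exist}.
\end{proof}

In the two examples below, $W$ is the five-dimensional orthogonal representation of $\Sp_4$. Its isotropic lines correspond to Lagrangian planes in $\bbC^4$.

\begin{example}\label{eg:exc}
Let $u,v$ be algebraically independent. Consider the semisimple classes of $\Sp_4$ with eigenvalues
\[
(u,u^{-1},-u,-u^{-1}),\qquad(v,v^{-1},1,1),\qquad(-v,-v^{-1},1,1).
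\]
They are exceptional.

Delete the positions at which $\alpha$ vanishes. Then $\alpha$ is Weyl conjugate to the minimal imaginary root of $\widetilde E_6$. An imaginary summand in a proper decomposition would have rank three and all multiplicities at most one. The complementary summand would have rank one and eigenvalues $(\pm u^{\pm1},1,1)$, so it would not lie in $R_q$. Thus $\alpha\in\Sigma_q$. There is an irreducible solution in $\GL_4$, but none in $\Sp_4$.

The latter can also be checked directly. On $W$, the three matrices have the eigenvalues $-1$, $v$ and $-v^{-1}$ respectively, each with multiplicity two. These numbers have product one, so they define a character $\psi$. For $W\otimes\psi^{-1}$, the right side of \eqref{eq:scott} is $-1$. Hence $W$ contains $\psi$ or $\psi^{-1}$. As $\psi^2\neq1$, this line is isotropic, and every symplectic solution preserves a Lagrangian plane.
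\end{example}

\begin{example}\label{eg:minus}
Take six copies of the class of non-central involutions in $\Sp_4$. Their type lies in the fundamental region and is none of the special types of \cite[Section 5]{CB03}. It therefore satisfies the defining inequality of $\Sigma_q$ for every decomposition into positive roots, and there is an irreducible solution in $\GL_4$.

Each involution acts on $W$ as minus a reflection. For six reflections with product one, Scott's theorem \cite{Sc} shows that the common fixed space has codimension at most three. It thus contains an isotropic line, and no symplectic solution is irreducible. Here $\sum\dim\cC_i=24>2\dim\Sp_4$, so the classes are not exceptional. The hypothesis on $-1$ in Theorem \ref{thm:main} therefore cannot be omitted.
\end{example}

\end{document}
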